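\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}

\title{\Large\bf The size and spectral radius of $3$-graphs with large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured that, for fixed $r$ and large $k$, the complete hypergraph on $(r-1)k+1$ vertices has the fewest edges among all $r$-uniform hypergraphs that are not $k$-colorable.
This is classical for $r=2$, and a construction of Alon from 1985 shows that it fails for $r\ge4$.
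We prove the conjecture in the remaining case $r=3$: for large $k$, every $3$-graph $G$ with $\chi(G)>k$ has at least $\binom{2k+1}{3}$ edges, and $K_{2k+1}^3$ is the only extremal example.
We also obtain an exact analogue of Wilf's theorem.
For all sufficiently large $p$ and $k$, the $p$-spectral radius of such a $3$-graph satisfies
\[
        \lambda^{(p)}(G)\ge 2k(2k-1)(2k+1)^{1-3/p},
\]
with the same case of equality.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

An $r$-graph $G$ consists of a finite vertex set $V=V(G)$ and a family of $r$-subsets of $V$, called edges.
We denote the number of edges by $|G|$, the number of edges inside a set $U\subseteq V$ by $e(U)$, and the complete $r$-graph on $n$ vertices by $K_n^r$.
A set of vertices is independent if it contains no edge.
The chromatic number $\chi(G)$ is the least number of independent sets that cover $V$.
For $p\ge1$, the $p$-spectral radius of Keevash--Lenz--Mubayi~\cite{KLM} is
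\[
        \lambda^{(p)}(G)=\max_{\|x\|_p=1}\ r!\sum_{e\in G}\prod_{v\in e}x_v .
\]
It tends to $r!|G|$ as $p\to\infty$, so inequalities for $\lambda^{(p)}$ refine inequalities for the number of edges; see Nikiforov~\cite{Nikiforov}.

Two extremal problems connect $\lambda^{(p)}$ with the chromatic number.
The first is to maximize $\lambda^{(p)}$ over $k$-colorable $r$-graphs of a given order.
It was solved by Kang--Nikiforov--Yuan~\cite{KNY} for $r=3$ and by Liu--Luo~\cite{LiuLuo} for $r\ge4$, and its solution gives a spectral certificate that no $k$-coloring exists.
The second is to minimize $\lambda^{(p)}$ over $r$-graphs that are not $k$-colorable, and its solution would certify that a $k$-coloring does exist.
For $r=p=2$ this is Wilf's theorem~\cite{Wilf}, which says that $K_{k+1}$ is a minimizer.
Cooper--Dutle~\cite{CooperDutle} extended Wilf's inequality to $\chi(G)\le\lambda^{(r)}(G)/(r-1)!+1$, but for $r\ge3$ large complete hypergraphs are far from attaining this bound.

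For hypergraphs, the second problem is difficult already when $p=\infty$.
Let $m(r,k)$ be the least number of edges in an $r$-graph with chromatic number greater than $k$.
It is well known that $m(2,k)=\binom{k+1}2$, and Erd\H{o}s proposed the following extension.

\begin{conjecture}[{Erd\H{o}s~\cite{Erdos}; see also~\cite{Alon}}]
\label{conj:erdos}
For every $r$ and all sufficiently large $k$,
\[
        m(r,k)=\binom{(r-1)k+1}{r}.
\]
\end{conjecture}

Some lower bound on $k$ is needed, because the Fano plane has only seven edges and is not $2$-colorable.
Alon~\cite{Alon} disproved the conjecture for large $r$ using Tur\'an systems.
Together with known bounds on Tur\'an numbers, his construction works for every $r\ge4$ (see Section~\ref{sec:concluding}).
Akolzin--Shabanov~\cite{AkolzinShabanov} gave general bounds on $m(r,k)$ for large $k$, and Cherkashin--Petrov~\cite{CherkashinPetrov} proved that $m(r,k)/k^r$ converges as $k\to\infty$.
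The case $r=3$ remained open even asymptotically.
Here the conjectured limit is $4/3$, while the best lower bound we know of, due to Cherkashin~\cite{Cherkashin}, is about $0.324$.
The survey~\cite{RaigorodskiiCherkashin} contains further history.

We settle this last case of Conjecture~\ref{conj:erdos}.

\begin{theorem}
\label{thm:edges}
There is $k_0$ such that the following holds for all $k\ge k_0$.
If $G$ is a $3$-graph with $\chi(G)>k$, then
\[
        |G|\ge\binom{2k+1}{3}.
\]
Equality holds if and only if $G$ consists of $K_{2k+1}^3$ and isolated vertices.
\end{theorem}

The same hypergraph solves the spectral problem for all large $p$.

\begin{theorem}
\label{thm:spectral}
There are $k_0$ and $p_0$ such that the following holds for all $k\ge k_0$ and $p\ge p_0$.
If $G$ is a $3$-graph with $\chi(G)>k$, then
\[
        \lambda^{(p)}(G)\ge\lambda^{(p)}(K_{2k+1}^3)=2k(2k-1)(2k+1)^{1-3/p}.
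\]
Equality holds if and only if $G$ consists of $K_{2k+1}^3$ and isolated vertices.
\end{theorem}

The order of $G$ is unrestricted in both theorems.
We do not compute $k_0$ or $p_0$, and the proof does not reach $p=3$.
At $p=3$ the inequality would imply Tur\'an's conjecture on the tetrahedron, as we explain in Section~\ref{sec:concluding}.

Both results follow from one coloring criterion.

\begin{theorem}
\label{thm:density}
There are $k_0$ and $\theta\in(0,1)$ such that the following holds for all $k\ge k_0$.
Let $G$ be a $3$-graph that contains no $K_{2k+1}^3$ and satisfies
\begin{equation}\label{eq:density}
        e(U)\le\binom{2k+1}{3}\left(\frac{|U|}{2k+1}\right)^{\theta}
        \qquad\text{whenever }|U|\ge2k+1 .
\end{equation}
Then $\chi(G)\le k$.
\end{theorem}

Here is an outline of the argument.
Suppose that $G$ has $N^3/6$ edges.
If $G$ is complete, then a color class meets about $N^2$ edges at most.
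The main step is to show that every $3$-graph that is far from complete has an independent set meeting noticeably more than $N^2$ edges.
We look for this set in three ways.
The first is the random-order construction underlying the Caro--Tuza bound~\cite{CaroTuza}.
Its standard analysis loses a constant factor.
We recover almost all of this factor by applying an inequality of Sah--Sawhney--Stoner--Zhao~\cite{SSSZ} to every link and averaging over the links.
This succeeds unless a typical edge has vertices of high degree.
In that case we try triples through a vertex of maximum degree.
If these also fail, then the vertices of high degree account for most of the degree sum, and we take two of them together with a random independent set of vertices of low degree.
Only almost complete $3$-graphs resist all three attempts.

Removing color classes greedily now shows that a counterexample to Theorem~\ref{thm:density} has an almost complete subgraph on about $2k$ vertices.
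We color this subgraph with pairs and a few triples, and extend the coloring to the other vertices at random.

Section~\ref{sec:preliminaries} contains the probabilistic and analytic tools.
Section~\ref{sec:independent} proves the statement about independent sets.
Theorem~\ref{thm:density} is proved in Section~\ref{sec:density}, and Theorems~\ref{thm:edges} and~\ref{thm:spectral} are deduced in Section~\ref{sec:deductions}.
Section~\ref{sec:concluding} discusses other values of $r$ and $p$.

\section{Preliminaries}
\label{sec:preliminaries}

In a $3$-graph, $\deg(v)$ is the number of edges containing $v$, and $\deg(u,v)$ is the number containing two distinct vertices $u$ and $v$.
We set $\deg(v,v)=0$.
The link of $v$ is the graph formed by the pairs $yz$ for which $vyz$ is an edge.
We write $h(I)$ for the number of edges that meet a set $I$, and $z_+=\max\{z,0\}$.

We use Harris's inequality~\cite{Harris}: if the elements of a random set are chosen independently, then the probability that several decreasing events all occur is at least the product of their probabilities.
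We also need the following lower bound on the independence polynomial.

\begin{lemma}[Sah--Sawhney--Stoner--Zhao~\cite{SSSZ}]
\label{lem:sssz}
For every graph $H$ and every $\omega>0$,
\[
        \sum_{I\text{ independent in }H}\omega^{|I|}
        \ge
        \prod_{y\in V(H)}\bigl(1+(\deg_H(y)+1)\omega\bigr)^{1/(\deg_H(y)+1)} .
\]
\end{lemma}

\begin{corollary}
\label{cor:sssz}
Select each vertex of a graph $H$ independently with probability $\omega/(1+\omega)$.
The selected set is independent with probability at least
\[
        \exp\left(-\int_0^\omega\sum_{y\in V(H)}\frac{z\deg_H(y)}{1+z\deg_H(y)}\dd z\right).
\]
\end{corollary}

\begin{proof}
The probability equals the sum in Lemma~\ref{lem:sssz} divided by $(1+\omega)^{|V(H)|}$.
For a vertex of degree $j$,
\[
        \log(1+\omega)-\frac{\log(1+(j+1)\omega)}{j+1}
        =\int_0^\omega\frac{jz\dd z}{(1+z)(1+(j+1)z)}
        \le\int_0^\omega\frac{jz\dd z}{1+jz}.\qedhere
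\]
\end{proof}

The next lemma estimates the integrals that arise from Corollary~\ref{cor:sssz}.
For $0<u\le1$ and $t\ge0$, put
\[
        \Lambda_u(t)=\int_0^t\frac{z\dd z}{1+uz}=\frac{ut-\log(1+ut)}{u^2}.
\]
Note that $\Lambda_1(t)\le\Lambda_u(t)\le t^2/2$.

\begin{lemma}
\label{lem:integral}
If $0<u\le1$ and $0\le f\le1$, then
\[
        \int_0^\infty\exp\left(-f\Lambda_u(t)-(1-f)\frac{t^2}2\right)\dd t
        \ge\frac{37}{30}+\frac34u-\frac83(1-f)u .
\]
\end{lemma}

\begin{proof}
Let $P(t)=\ee^{-\Lambda_u(t)}$ and $g=\int_0^\infty P(t)\dd t$.
Since $\ee^{-z}\ge1-z$, it suffices to prove that
\begin{equation}\label{eq:two-integrals}
        g\ge\frac{37}{30}+\frac34u
        \qquad\text{and}\qquad
        \int_0^\infty P(t)\left(\frac{t^2}2-\Lambda_u(t)\right)\dd t\le\frac83u .
\end{equation}
We use the classical substitution for Ramanujan's $Q$-function (see~\cite{FGKP}).
For $w\ge0$, define $X=X(w)\ge0$ by $X-\log(1+X)=w^2/2$.
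Setting $t=X(uw)/u$ gives $\Lambda_u(t)=w^2/2$, and hence
\begin{equation}\label{eq:g}
        g=\int_0^\infty \ee^{-w^2/2}X'(uw)\dd w=\frac1u\int_0^\infty w\,\ee^{-w^2/2}X(uw)\dd w .
\end{equation}

Let $Q(w)=w+w^2/3+w^3/36-w^4/270$.
On $[0,13]$ we have $Q\ge0$ and
\[
        w(1+Q)-QQ'=\frac{w^5}{720}+\frac{7w^6}{9720}-\frac{w^7}{18225}\ge0 .
\]
Dividing by $1+Q$ and integrating gives $Q-\log(1+Q)\le w^2/2$, so $Q\le X$ on $[0,13]$.
On $[13,\infty)$ the function $Q$ decreases and $X$ increases.
Thus $Q\le X$ everywhere, and \eqref{eq:g} yields
\[
        g\ge\sqrt{\frac\pi2}\left(1+\frac{u^2}{12}\right)+\frac23u-\frac4{135}u^3 .
\]
Write $u=1/2+z$, where $|z|\le1/2$.
The right-hand side exceeds $37/30+3u/4$ by at least
\[
        0.0007-0.0012|z|+0.05z^2-0.03|z|^3>0 .
\]
This proves the first inequality in \eqref{eq:two-integrals}.

For the second, use $tP=-(1+ut)P'$ and integrate by parts to get
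\[
        \int_0^\infty tP\dd t=1+ug,
        \qquad
        \int_0^\infty t^2P\dd t=\int_0^\infty(1+2ut)P\dd t=g+2u(1+ug).
\]
From $X'=w(1+X)/X$ we obtain
\[
        X''=\frac{(1+X)(X^2-w^2)}{X^3}=\frac{2(1+X)}{X^3}\int_0^X\frac{z^2\dd z}{1+z}\ge\frac23 .
\]
Another integration by parts therefore gives
\[
        \int_0^\infty P\Lambda_u\dd t
        =\frac12\int_0^\infty w^2\ee^{-w^2/2}X'(uw)\dd w
        =\frac g2+\frac u2\int_0^\infty w\,\ee^{-w^2/2}X''(uw)\dd w
        \ge\frac g2+\frac u3 .
\]
So the second integral in \eqref{eq:two-integrals} is at most $(2/3+ug)u$.
By \eqref{eq:g}, the product $ug$ increases with $u$.
At $u=1$ it equals $\int_0^\infty(1+t)\ee^{-t}\dd t=2$, which finishes the proof.
\end{proof}

Vertices of small degree will be colored by a standard random greedy procedure.
Degeneracy alone does not give a bound of the following strength (see Kostochka--R\"odl~\cite{KostochkaRodl}), which is why the number of vertices is restricted.

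\begin{lemma}
\label{lem:extension}
Let $q\ge2$, let $G$ be a $3$-graph with fewer than $2^{\lfloor q/2\rfloor}$ vertices, and let $S\subseteq V(G)$ have size at most $2q$.
Suppose that $V(G)$ has an ordering that begins with $S$, in which every vertex outside $S$ is the last vertex of at most $q^2/100$ edges.
Then $\chi(G)\le q$.
\end{lemma}

\begin{proof}
Take a uniformly random injection from $S$ to $[q]\times[2]$, and color each vertex of $S$ by the first coordinate of its image.
No color is used three times on $S$.
Now process the other vertices in order.
A color is blocked at $v$ if it appears on both other vertices of an edge with last vertex $v$.
If at most $q/2$ colors are blocked, give $v$ a uniformly random unblocked color.
Otherwise say that $v$ fails, and give it a uniformly random color from $[q]$.
If no vertex fails, the coloring is proper.

Any $s\le q$ given vertices receive prescribed colors with probability at most $(2/q)^s$.
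Put $j=\lfloor q/2\rfloor\ge q/3$.
If $v$ fails, then there are $j$ edges with last vertex $v$ whose remaining pairs are monochromatic in distinct colors, and hence disjoint.
The probability of this is at most
\[
        \binom{\lfloor q^2/100\rfloor}{j}q^j\left(\frac2q\right)^{2j}
        \le\left(\frac{4\ee q}{100j}\right)^j\le2^{-j}.
\]
The lemma follows from the union bound.
\end{proof}

\section{Independent sets that meet many edges}
\label{sec:independent}

This section is devoted to the following proposition.

\begin{proposition}
\label{prop:key}
Let $G$ run through a sequence of $3$-graphs with $N=(6|G|)^{1/3}\to\infty$.
Suppose that
\begin{equation}\label{eq:hypothesis}
        \max\{h(I): I\text{ is independent in }G\}\le(1+o(1))N^2 .
\end{equation}
Then there is $A\subseteq V(G)$ with $|A|=(1+o(1))N$ and $e(A)=(1-o(1))|G|$.
\end{proposition}

We fix such a sequence for the rest of the section.
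Every subsequence satisfies the same hypothesis, so it is enough to find $A$ along some subsequence.
We may therefore assume that all the bounded quantities below converge.

\subsection{Normalization and random independent sets}

By \eqref{eq:hypothesis}, all degrees are $O(N^2)$.
Consider the $\lceil\sqrt N\rceil$ vertices of largest degree.
The sum of $\deg(u,v)$ over their pairs is at most the sum of their degrees, so one such pair has $\deg(u,v)=O(N^{3/2})$.
Every pair is independent, so $\deg(u)+\deg(v)\le(1+o(1))N^2$.
Delete these $\lceil\sqrt N\rceil$ vertices.
This removes $o(N^3)$ edges, preserves \eqref{eq:hypothesis}, and leaves maximum degree at most $(1/2+o(1))N^2$.
After multiplying $N$ by a factor $1+o(1)$, we may thus assume that
\[
        \deg(v)\le N^2/2\quad\text{for all }v,
        \qquad
        (1-o(1))N^3\le6|G|\le N^3 .
\]

Define normalized degrees and two measures on $V$ by
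\[
        d_v=\frac{2\deg(v)}{N^2},\qquad
        \ell_{vy}=\frac{\deg(v,y)}N,\qquad
        \nu(S)=\frac{|S|}N,\qquad
        \mu(S)=\int_Sd_v\dd\nu(v).
\]
Then
\begin{equation}\label{eq:normalization}
        0\le d_v\le1,\qquad
        \int\ell_{vy}\dd\nu(y)=d_v,\qquad
        1-o(1)\le\mu(V)\le1 .
\end{equation}

\begin{lemma}
\label{lem:random-order}
Let $J$ and $W$ be disjoint sets of vertices with $|J|\le2$.
Let $W_t$ contain each vertex of $W$ independently with probability $t/(N+t)$.
For $v\in W$, let $\rho_v(t)$ be the probability that $J\cup W_t$ contains no edge of the link of $v$.
Then, for every fixed $T>0$ and uniformly in $J$ and $W$,
\[
        \frac{2h(J)}{N^2}+\int_W\int_0^T\rho_v(t)\dd t\dd\mu(v)\le2+o(1).
\]
\end{lemma}

\begin{proof}
Give the vertices $v\in W$ independent arrival times $t_v$ with $\Pr(t_v\le t)=t/(N+t)$.
Accept $v$ if $t_v\le T$ and the set consisting of $J$ and all earlier arrivals contains no edge of the link of $v$.
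Let $I$ consist of $J$ and the accepted vertices.
Then $I$ is independent, and for $v\in W$,
\[
        \Pr(v\in I)=\int_0^T\rho_v(t)\frac{N\dd t}{(N+t)^2}=\frac{1+o(1)}N\int_0^T\rho_v(t)\dd t .
\]
We have
\[
        h(I)\ge h(J)+\sum_{v\in I\setminus J}\deg(v)-\sum_{\{u,v\}\subseteq I,\ \{u,v\}\not\subseteq J}\deg(u,v).
\]
Vertices arrive by time $T$ independently, each with probability at most $T/N$.
Hence the last sum has expectation at most $3|G|(T/N)^2+|J|N^2(T/N)=O(N)$.
Take expectations, multiply by $2/N^2$, and apply \eqref{eq:hypothesis}.
\end{proof}

\subsection{The distribution of the degrees}

Taking $J=\emptyset$ in Lemma~\ref{lem:random-order} shows that a typical edge has vertices of high degree.

\begin{lemma}
\label{lem:mean-degree}
We have
\[
        \int\bigl(d_v-(0.55-d_v)_+\bigr)\dd\mu(v)\ge0.693-o(1).
\]
\end{lemma}

\begin{proof}
Let $J=\emptyset$ and $W=V$.
For a vertex $v$ with $d_v>0$, put
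\[
        b_v=\frac1{d_v}\int\ell_{vy}\sqrt{d_y}\dd\nu(y),\qquad
        s_v=\frac1{d_v}\int\ell_{vy}\,d_y\dd\nu(y),\qquad
        f_v=\frac{b_v^2}{s_v},\qquad
        u_v=s_v\sqrt{d_v}.
\]
Thus $b_v$ and $s_v$ are the first two moments of $\sqrt{d_y}$ under the probability measure $\ell_{vy}\dd\nu(y)/d_v$.
In particular, $f_v,u_v\in(0,1]$.
Corollary~\ref{cor:sssz}, applied to the link of $v$ with $\omega=t/N$, gives
\[
        \rho_v(t)\ge\exp\left(-\int_0^t\int\frac{z\ell_{vy}}{1+z\ell_{vy}}\dd\nu(y)\dd z\right).
\]
By the Cauchy--Schwarz inequality and $\mu(V)\le1$,
\[
        (d_vb_v)^2
        \le\int\frac{\ell_{vy}^2\dd\nu(y)}{1+z\ell_{vy}}\int d_y(1+z\ell_{vy})\dd\nu(y)
        \le(1+zd_vs_v)\int\frac{\ell_{vy}^2\dd\nu(y)}{1+z\ell_{vy}} .
\]
It follows that
\[
        \int\frac{z\ell_{vy}\dd\nu(y)}{1+z\ell_{vy}}
        =zd_v-z^2\int\frac{\ell_{vy}^2\dd\nu(y)}{1+z\ell_{vy}}
        \le zd_v\left(\frac{f_v}{1+zd_vs_v}+1-f_v\right).
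\]
Integrating over $z$, we obtain
\begin{equation}\label{eq:rho}
        \rho_v(t)\ge\exp\left(-f_v\Lambda_{u_v}\bigl(t\sqrt{d_v}\bigr)-(1-f_v)\frac{d_vt^2}2\right).
\end{equation}

Let $\kappa(d)=\min\{37/(30\sqrt d),5\}$, and fix $\varepsilon>0$.
We claim that, for $T$ large in terms of $\varepsilon$ only,
\begin{equation}\label{eq:per-vertex}
        \int_0^T\rho_v(t)\dd t\ge\kappa(d_v)+\frac34s_v-\frac83(s_v-b_v^2)-\varepsilon .
\end{equation}
If $d_v\ge1/25$, this follows from \eqref{eq:rho} and Lemma~\ref{lem:integral}, because the right-hand side of \eqref{eq:rho} has integral at most $5\int_{T/5}^\infty(1+t)\ee^{-t}\dd t$ over $[T,\infty)$.
If $d_v<1/25$, then $\rho_v(t)\ge \ee^{-t^2/50}$.
This function has integral $5\sqrt{\pi/2}>6$ over $[0,\infty)$, whereas the right-hand side of \eqref{eq:per-vertex} is less than $6$.

The variance $s_v-b_v^2$ is at most $d_v^{-1}\int\ell_{vy}(\sqrt{d_y}-5/6)^2\dd\nu(y)$.
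Insert this in \eqref{eq:per-vertex}, integrate with respect to $\mu$, and use $\int\ell_{vy}\dd\nu(v)=d_y$.
As $\varepsilon$ is arbitrary, Lemma~\ref{lem:random-order} gives
\begin{equation}\label{eq:phi}
        \int\varphi(d_v)\dd\mu(v)\le2+o(1),
        \qquad\text{where}\quad
        \varphi(d)=\kappa(d)+\frac34d-\frac83\left(\sqrt d-\frac56\right)^2 .
\end{equation}

The lemma will follow from \eqref{eq:phi} once we show that, for $0<d\le1$,
\begin{equation}\label{eq:lines}
        \varphi(d)\ge2+0.3\bigl(0.693-d+(0.55-d)_+\bigr)
        =\max\{2.2079-0.3d,\ 2.3729-0.6d\}.
\end{equation}
If $\kappa(d)=5$, then $\varphi(d)>3$.
Otherwise we use the inequality
\[
        \frac1{b+z}=\frac1b-\frac z{b^2}+\frac{z^2}{b^2(b+z)}\ge\frac1b-\frac z{b^2}+\frac{z^2}{b^2}
        \qquad(0<b+z\le1).
\]
Writing $\sqrt d=5/6+z$, we get
\[
        \varphi(d)+0.3d\ge2.2091-0.026|z|+0.159z^2\ge2.208 .
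\]
Writing instead $\sqrt d=7/10+z$, we get
\[
        \varphi(d)+0.6d\ge2.375-0.085|z|+1.2z^2\ge2.373 .
\]
This proves \eqref{eq:lines}.
\end{proof}

\subsection{The link of a vertex of maximum degree}

Let $x$ be a vertex of maximum degree, let $L$ be its link, and put
\[
        \Delta=\lim d_x,\qquad c=1-\frac\Delta2,\qquad \delta=\Delta-c .
\]
Lemma~\ref{lem:mean-degree} shows that $0.693\le\Delta\le1$.
Hence $\delta>0$, $c\ge1/2$, and $c\Delta\le1/2$.

Call a pair $uv$ thick if $\deg(u,v)>N^{3/2}$.
Each vertex is in at most $\sqrt N$ thick pairs.
Call an ordered pair $(y,z)$ exceptional if $x,y,z$ are not distinct or two of them form a thick pair.
Each vertex has $\mu$-measure at most $1/N$, so the exceptional pairs have $(\mu\times\mu)$-measure $o(1)$.
Applying \eqref{eq:hypothesis} to the triples $\{x,y,z\}$, we find a positive $\varepsilon=o(1)$ such that
\begin{equation}\label{eq:triple}
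        d_y+d_z\le2c+\varepsilon
        \qquad\text{whenever $(y,z)$ is not exceptional and $yz\notin L$.}
\end{equation}
Define
\[
        A=\{v\ne x:d_v>c+\varepsilon\},\qquad B=V\setminus(A\cup\{x\}),
\]
and
\[
        a=\lim\nu(A),\qquad\alpha=\lim\mu(A),\qquad\beta=\lim\mu(B)=1-\alpha .
\]
Let $L[A,B]$ and $L[B]$ be the sets of edges of $L$ between $A$ and $B$ and inside $B$, respectively, and put
\[
        \sigma_1=\lim\frac{2|L[A,B]|}{N^2},\qquad\sigma_2=\lim\frac{2|L[B]|}{N^2}.
\]
Since $d_v\ge1/2$ on $A$, only $o(N^2)$ pairs in $A$ are exceptional.
By \eqref{eq:triple}, all other pairs in $A$ belong to $L$.
Counting the edges of $L$, and using $d_v\le d_x$, we get
\begin{equation}\label{eq:budget}
        \sigma_1+\sigma_2=\Delta-a^2,
        \qquad
        \frac\alpha\Delta\le a\le\sqrt\Delta .
\end{equation}

\begin{lemma}
\label{lem:alpha-large}
We have $\alpha>5/8$.
\end{lemma}

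\begin{proof}
Suppose that $\alpha\le5/8$, and put
\[
        E=\lim\int_A(d_y-c)\dd\mu(y),
        \qquad
        \xi=\frac1\beta\lim\int_B(c-d_z)\dd\mu(z)\ge0 .
\]
The integral of $d_y+d_z-2c$ over $A\times B$ with respect to $\mu\times\mu$ tends to $\beta E-\alpha\beta\xi$.
By \eqref{eq:triple}, the pairs outside $L$ contribute at most $o(1)$.
On the pairs in $L$ the integrand is at most $\delta+o(1)$, and these pairs have measure at most $\Delta c\sigma_1/2+o(1)$.
By \eqref{eq:budget}, $\sigma_1\le\Delta(1-\alpha^2)=\Delta\beta(1+\alpha)$.
Dividing by $\beta$ and using $c\Delta\le1/2$, we obtain
\begin{equation}\label{eq:excess}
        E\le\alpha\xi+\frac{1+\alpha}4\,\delta\Delta .
\end{equation}

On the other hand, Lemma~\ref{lem:mean-degree} and Jensen's inequality on $B$ give
\begin{equation}\label{eq:jensen}
        0.693\le c+E-\beta\xi-\beta(0.55-c+\xi)_+ .
\end{equation}
Let $\gamma=(\alpha-\beta)_+$.
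Then $0\le\gamma\le1/4\le\beta$ and $1+\alpha\le(3+\gamma)/2$.
Moreover,
\[
        (\alpha-\beta)\xi-\beta(0.55-c+\xi)_+\le\gamma\xi-\gamma(0.55-c+\xi)=\gamma(c-0.55).
\]
Substituting \eqref{eq:excess} in \eqref{eq:jensen} now yields
\[
        0.693\le1-\frac\Delta2+\frac{3+\gamma}8\,\Delta\left(\frac{3\Delta}2-1\right)+\gamma\left(0.45-\frac\Delta2\right).
\]
The right-hand side is affine in $\gamma$ and convex in $\Delta$.
So its maximum over $\Delta\in[0.69,1]$ and $\gamma\in[0,1/4]$ is attained at a corner.
At $(\Delta,\gamma)=(0.69,0)$, $(0.69,1/4)$, $(1,0)$, and $(1,1/4)$, its values are less than $0.665$, $0.692$, $0.688$, and $0.691$, respectively.
This is a contradiction.
\end{proof}

By \eqref{eq:budget} and Lemma~\ref{lem:alpha-large}, we have $\Delta\ge\alpha^{2/3}>0.73$, and so $c<0.635$.
We now add random vertices of $B$ to a pair of vertices of high degree.

\begin{lemma}
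\label{lem:pair-extension}
We have
\[
        \Delta+\frac\alpha a+1.475\beta-\frac{c(\Delta-a^2)}a\le2 .
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:random-order} with $J=\{x,y\}$ and $W=B$, and average over a uniformly random $y\in A$.
The average of $\deg(x,y)$ is $O(N)$, so the average of $2h(J)/N^2$ tends to $\Delta+\alpha/a$.

Fix $v\in B$.
For $u\in\{x,y\}$, let $N\ell^B_{uv}$ be the number of $z\in B$ with $uvz\in G$.
Let $N^2d_v'/2$ be the number of edges of the link of $v$ between $A$ and $B$, and let $N^2d_v''/2$ be the number inside $B$.
Thus $d_v'+d_v''\le d_v\le c+o(1)$.

The set $W_t$ misses a given vertex with probability at least $\ee^{-t/N}$, and it fails to contain a given pair with probability at least $\ee^{-t^2/N^2}$.
If $yv\notin L$, then Harris's inequality gives
\[
        \rho_v(t)\ge\exp\left(-(\ell^B_{xv}+\ell^B_{yv})t-d_v''t^2/2\right).
\]
We use the tangent-line bound $\ee^{-z}\ge \ee^{-t^2/2}(1+t^2/2-z)$ and the integrals
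\[
        \int_0^\infty\Bigl(1+\frac{t^2}2\Bigr)\ee^{-t^2/2}\dd t=\frac32\sqrt{\frac\pi2}>\frac{15}8,\qquad
        \int_0^\infty t\,\ee^{-t^2/2}\dd t=1,\qquad
        \int_0^\infty\frac{t^2}2\ee^{-t^2/2}\dd t<0.627 .
\]
For a sufficiently large absolute constant $T$, they give
\begin{equation}\label{eq:light}
        \int_0^T\rho_v(t)\dd t
        \ge\frac{15}8-\left(\ell^B_{yv}+0.627d_v''\right)-\left(\frac{15}8\mathbf 1_{yv\in L}+\ell^B_{xv}\right).
\end{equation}
This also holds when $yv\in L$, since the right-hand side is then at most $0$.

The average over $y$ of the first bracket in \eqref{eq:light} is
\[
        \frac{d_v'}{2\nu(A)}+0.627d_v''
        \le\max\left\{\frac c{2a},\ 0.627c\right\}+o(1)\le0.4+o(1),
\]
because $c/(2a)\le c\Delta/(2\alpha)\le0.4$ and $c<0.635$.
The second bracket, averaged over $y$ and integrated over $v\in B$ with respect to $\mu$, is at most
\[
        \frac{15}8\cdot\frac{c\sigma_1}{2a}+c\sigma_2+o(1)\le\frac{c(\Delta-a^2)}a+o(1),
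\]
by \eqref{eq:budget} and $a\le1$.
Since $15/8-0.4=1.475$, the result follows from Lemma~\ref{lem:random-order}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Regard the left-hand side in Lemma~\ref{lem:pair-extension} as a function of $a$.
Its derivative is $(c(a^2+\Delta)-\alpha)/a^2$.
This is nonnegative for $a\ge\alpha/\Delta$, because
\[
        c(a^2+\Delta)\ge2ca\sqrt\Delta\ge a\Delta\ge\alpha .
\]
We may therefore replace $a$ by $\alpha/\Delta$.
This gives $F(\alpha)\le0$, where
\[
        F(z)=1.475(1-z)-2(1-\Delta)-c\left(\frac{\Delta^2}z-\frac z\Delta\right).
\]
The function $F$ is concave for $z>0$, and $5/8<\alpha\le\Delta^{3/2}$.
We evaluate $F$ at the two ends of this range.

First, $F(5/8)=0.553125-\Theta(\Delta)$, where
\[
        \Theta(\Delta)=\frac{37}{16}-2\Delta+\frac85\Delta^2-\frac45\Delta^3-\frac5{8\Delta}.
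\]
The function $\Theta$ is concave on $[2/3,1]$, with $\Theta(0.8)=0.54565$ and $\Theta'(0.8)=0.0005625$.
Hence $\Theta<0.546$ on this interval, and $F(5/8)>0$.
Second,
\[
        F(\Delta^{3/2})=(1-\Delta)\left(1.475\left(1+\frac\Delta{1+\sqrt\Delta}\right)-2\right).
\]
Since $\Delta>0.73$, the second factor is at least $1.475\cdot1.365-2>0$.

By concavity, $F(\alpha)\le0$ is possible only if $\alpha=\Delta^{3/2}$ and $\Delta=1$.
Then $a=1$ by \eqref{eq:budget}, so $|A|=(1+o(1))N$.
Also $\mu(V\setminus A)=o(1)$, so only $o(N^3)$ edges meet $V\setminus A$.
\end{proof}

\section{Proof of Theorem~\ref{thm:density}}
\label{sec:density}

We begin by turning Proposition~\ref{prop:key} into a stability statement for the chromatic number.

\begin{lemma}
\label{lem:stability}
Let $k\to\infty$, and let $G$ be a $3$-graph with $|G|\le(4/3+o(1))k^3$ and $\chi(G)\ge(1-o(1))k$.
Then there is $A_0\subseteq V(G)$ with $|A_0|=(2+o(1))k$ and $e(A_0)=(4/3+o(1))k^3$.
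\end{lemma}

\begin{proof}
For a $3$-graph $H$ with at least one edge, let $\eta(H)$ be the maximum of $h(I)/(6|H|)^{2/3}$ over its independent sets $I$.
We first note that $\eta(H)\ge1-o(1)$ as $|H|\to\infty$.
Indeed, along any sequence with $\eta(H)\le1$, Proposition~\ref{prop:key} supplies a set $A$.
A random pair from $A$ meets each edge inside $A$ with probability $(6+o(1))/|A|$, and so meets at least $(1-o(1))(6|H|)^{2/3}$ edges on average.

Let $G_0=G$.
While $G_i$ has an edge, obtain $G_{i+1}$ by deleting an independent set that meets the largest number of edges.
Put $N_i=(6|G_i|)^{1/3}$ and $\eta_i=\eta(G_i)$.
Then $N_i^3-N_{i+1}^3=6\eta_iN_i^2$, which implies
\begin{equation}\label{eq:step}
        N_i-N_{i+1}\ge2\eta_i .
\end{equation}
Let $M$ be the first index with $N_M<k^{1/4}$.
Then $\chi(G_M)\le|G_M|+1=o(k)$.
So there is a positive $\varepsilon=o(1)$ such that
\[
        M\ge(1-\varepsilon)k,\qquad N_0\le2(1+\varepsilon)k,\qquad \eta_i\ge1-\varepsilon\quad(i<M).
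\]
By \eqref{eq:step},
\[
        \sum_{i<M}(\eta_i-1+\varepsilon)\le(1+\varepsilon)k-(1-\varepsilon)^2k\le3\varepsilon k .
\]
The summands are nonnegative, so some $i\le\sqrt\varepsilon\,k$ has $\eta_i\le1+3\sqrt\varepsilon$.
For this $i$, we have $2(1-\varepsilon)(M-i)\le N_i\le N_0$, and hence $N_i=(2+o(1))k$.
Apply Proposition~\ref{prop:key} to the induced subgraph $G_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Suppose that no choice of $k_0$ and $\theta$ works.
Then there is a sequence of counterexamples $G$ along which $k\to\infty$ and $\theta\to0$.
By \eqref{eq:density}, every set $U\subseteq V$ satisfies
\begin{equation}\label{eq:crude}
        e(U)\le\frac43k^3\left(1+\frac{|U|}k\right)^\theta .
\end{equation}
We may assume that $G$ has no isolated vertices.
Then $|V|\le3|G|$, and \eqref{eq:crude} gives $|V|\le k^4$ far enough along the sequence.

\smallskip\noindent\emph{Step 1: an almost complete subgraph.}
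Let $\zeta=\max\{\theta,1/k\}$.
Repeatedly delete a vertex whose current degree is at most $\zeta k^2$, and let $U$ be the set that remains.
Order the deleted vertices in reverse order of deletion.
Lemma~\ref{lem:extension}, with $S=\emptyset$ and $q=\lceil10\sqrt\zeta\,k\rceil\ge10\sqrt k$, colors them with $o(k)$ colors.
Thus $\chi(G[U])\ge(1-o(1))k$.

We have $e(U)\ge\zeta k^2|U|/3$.
Comparing this with \eqref{eq:crude}, in which we may assume $\theta\le1/2$, gives $|U|/k=O(\zeta^{-2})=O(\theta^{-2})$.
Since $\theta^{\theta}\to1$, a second use of \eqref{eq:crude} gives $e(U)\le(4/3+o(1))k^3$.
By Lemma~\ref{lem:stability}, there is a set $A_0$ of $(2+o(1))k$ vertices in which only $o(k^3)$ triples are non-edges.

\smallskip\noindent\emph{Step 2: a partition of the vertices.}
Let $A$ be the set of all $v\in V$ that form a non-edge with at most $k^2/100$ pairs from $A_0\setminus\{v\}$.
Then $|A_0\setminus A|=o(k)$.
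Starting again from $G$, repeatedly delete a vertex outside $A\cup A_0$ whose current degree is at most $k^2/200$.
Let $Z\supseteq A\cup A_0$ be the set that remains.

Every vertex of $Z\setminus A_0$ has degree more than $k^2/200$ in $G[Z]$.
For vertices of $A$, this follows from the definition of $A$.
Writing $|Z\setminus A_0|=zk$, we get from \eqref{eq:crude} that
\[
        \frac43-o(1)+\frac z{600}\le\frac{e(Z)}{k^3}\le\frac43(4+z)^\theta .
\]
This shows first that $z$ is bounded, and then that $z=o(1)$.
Consequently $|A|=(2+o(1))k$, the set $Y=Z\setminus A$ has size $o(k)$, and each vertex of $A$ lies in at most $k^2/50$ non-edges inside $A$.

\smallskip\noindent\emph{Step 3: color classes of size three.}
Put $i=(|A|-2k)_+=o(k)$.
We claim that $A$ contains $i$ disjoint non-edges.
There is nothing to prove if $i=0$.
If $i=1$, the claim holds because $G$ contains no $K_{2k+1}^3$.
If $i\ge2$, then by \eqref{eq:density} and Bernoulli's inequality the number of non-edges inside $A$ is at least
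\[
        \binom{2k+i}3-\binom{2k+1}3\left(1+\frac{\theta(i-1)}{2k+1}\right)
        \ge(2-\theta)(i-1)k^2\ge\frac{ik^2}2 .
\]
Fewer than $i$ triples in $A$ can meet at most $3ik^2/50$ of these non-edges.
So we can choose $i$ disjoint ones greedily, and the claim follows.

Each $y\in Y$ forms a non-edge with more than $k^2/100$ pairs from $A_0\setminus\{y\}$.
Only $o(k^2)$ pairs from $A_0$ meet $A_0\setminus A$ or any other given set of $o(k)$ vertices.
We can therefore assign to each $y\in Y$ in turn a pair from $A$ that forms a non-edge with $y$ and avoids all vertices used so far.
We now have $i+|Y|$ disjoint independent triples.
They cover $Y$ and exactly $3i+2|Y|$ vertices of $A$.
Give each triple its own color.

\smallskip\noindent\emph{Step 4: the remaining vertices.}
There are $q=k-i-|Y|=(1-o(1))k$ unused colors.
The set $S$ of uncolored vertices of $Z$ satisfies
\[
        |S|\le(2k+i)-3i-2|Y|=2q .
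\]
List $S$ first, followed by the vertices of $V\setminus Z$ in reverse order of their deletion in Step~2.
In the subgraph induced by these vertices, each vertex outside $S$ is the last vertex of at most $k^2/200\le q^2/100$ edges.
Since $|V|\le k^4$, Lemma~\ref{lem:extension} colors this subgraph with the $q$ unused colors.
Hence $\chi(G)\le k$, a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{thm:edges} and~\ref{thm:spectral}}
\label{sec:deductions}

Take $k_0$ and $\theta$ from Theorem~\ref{thm:density}, and let $k\ge k_0$.

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Suppose that $\chi(G)>k$ and $|G|\le\binom{2k+1}3$.
Then \eqref{eq:density} holds, so $G$ contains $K_{2k+1}^3$ by Theorem~\ref{thm:density}.
This subgraph accounts for all edges of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Put $p_0=3/\theta>3$, and let $p\ge p_0$.
By Maclaurin's inequality and the power mean inequality, a constant vector is optimal for a complete $3$-graph.
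Thus $\lambda^{(p)}(K_{2k+1}^3)=6\binom{2k+1}3(2k+1)^{-3/p}$.

Suppose that $\chi(G)>k$ and $\lambda^{(p)}(G)\le\lambda^{(p)}(K_{2k+1}^3)$.
The normalized indicator vector of a nonempty set $U$ shows that $6e(U)|U|^{-3/p}\le\lambda^{(p)}(G)$.
Since $3/p\le\theta$, this gives \eqref{eq:density}.
By Theorem~\ref{thm:density}, $G$ contains a copy $K$ of $K_{2k+1}^3$.

Suppose that $G$ has an edge that is not an edge of $K$.
Start with the optimal vector for $K$, and give a small weight $\varepsilon>0$ to each vertex of this edge outside $K$.
The new edge contributes $\Omega(\varepsilon^3)$, while renormalizing costs $O(\varepsilon^p)$.
As $p>3$, we get $\lambda^{(p)}(G)>\lambda^{(p)}(K)$, a contradiction.
So $G$ consists of $K$ and isolated vertices, and equality holds.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

Both directions in which one might extend these results lead to Tur\'an's problem.
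A Tur\'an $(n,s,r)$-system is an $r$-graph on $n$ vertices with no independent set of size $s$.
Its chromatic number is at least $n/(s-1)$.
Let $t(s,r)$ be the limit, as $n\to\infty$, of the least edge density of such a system; see~\cite{Sidorenko,LiuPikhurko}.

\subsection*{Higher uniformity}

Alon's construction consists in taking a Tur\'an system with $n=(s-1)k+1$.
It is known that $t(r+1,r)$ is nonincreasing in $r$ and that $t(5,4)\le5/16$ (see~\cite{Sidorenko}).
For $r\ge4$ we thus have $t(r+1,r)\le5/16<(1-1/r)^r$.
Taking $s=r+1$ then gives fewer edges than $K^r_{(r-1)k+1}$ has, once $k$ is large.
So Conjecture~\ref{conj:erdos} holds exactly for $r\in\{2,3\}$.

\begin{problem}
Let $r\ge4$. Is it true that
\[
        \lim_{k\to\infty}\frac{m(r,k)}{k^r}=\min_{s\ge r}\frac{(s-1)^r\,t(s,r)}{r!}\,?
\]
\end{problem}

\subsection*{Smaller values of $p$}

In a smallest Tur\'an $(n,s,3)$-system, any two degrees differ by at most $n$.
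Indeed, one may replace a vertex by a copy of another vertex and add all triples that contain both copies.
By the AM--GM and power mean inequalities, such a system has $\lambda^{(p)}\le(t(s,3)+o(1))n^{3-3/p}$ for $p\ge3$.
If the inequality of Theorem~\ref{thm:spectral} holds for some $p\ge3$ and all large $k$, it follows that
\[
        t(s,3)\ge\left(\frac2{s-1}\right)^{3-3/p}\qquad\text{for every }s\ge3 .
\]
For $p=3$ and $s=4$, this is Tur\'an's conjectured bound $t(4,3)\ge4/9$.

\begin{problem}
Determine the values of $p$ for which $K_{2k+1}^3$ minimizes $\lambda^{(p)}$ among all $3$-graphs with chromatic number greater than $k$, for all sufficiently large $k$.
\end{problem}

\end{document}
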